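# THE SZEGŐ KERNEL AND FINITELY SMOOTH EMBEDDINGS INTO SPHERES

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The unit sphere is the model strongly pseudoconvex CR manifold, and the CR analogue of Nash's embedding problem asks which CR manifolds lie in a sphere of large dimension. For boundaries of domains this is a question about the boundary regularity of proper holomorphic maps into balls. Forstnerič [F1] and Løw [Lo] embedded every strongly pseudoconvex domain properly into a ball, and Løw's embeddings are continuous on the closure. Hakim [Ha] and Dor [Do] obtained continuous maps in codimension one, and Stensønes [St] obtained a small Hölder exponent.

On the other hand, a generic strongly pseudoconvex hypersurface has no $C^\infty$ CR embedding into any sphere [F1]; see also [Fa]. Smooth embeddings are known for other targets. Lempert [Le] used the sphere of a Hilbert space, and Herrmann, Hsiao, Marinescu and Shen [HHMS] used perturbed spheres. For maps between balls, enough smoothness forces rationality.

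**Theorem 1.1** (Forstnerič [F2]). *Let $n\ge1$ and $N>n+1$. A proper holomorphic map $\mathbb B^{n+1}\to\mathbb B^N$ which is of class $C^{N-n}$ up to the boundary near one boundary point is rational.*

Two questions remain between these extremes; see [F3, Hu, HJX] for their background.

1. Does every strongly pseudoconvex boundary have a CR embedding of class $C^k$ into a sphere, for a given finite $k\ge1$?
2. Does Theorem 1.1 hold with a degree of smoothness independent of the codimension?

For the second question, Huang [Hu] proved that $C^2$ suffices when $N\le 2n$. Huang, Ji and Xu [HJX] proved that $C^3$ suffices when $N\le (n+1)(n+2)/2$. As far as we know, the first question has been open even for $k=1$, and no non-rational example of class $C^1$ was known for the second. We answer the first question affirmatively and the second negatively. Both answers come from the following theorem.

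**Theorem 1.2.** *For each $n\ge1$ there is a constant $A_n$ with the following property. Let $X$ be a smooth compact embeddable strongly pseudoconvex CR manifold of dimension $2n+1$, let $\varphi$ be a smooth positive function on $X$, and let $k\ge1$. Then there is a CR map $F:X\to\mathbb C^N$ of class $C^k$ such that*
$$|F|^2=\varphi,\qquad N\le A_nk^{n+1}.$$
*The bound on $N$ cannot be replaced by $o(k^n)$, even when $X$ is a sphere.*

Løw [Lo] solved this equation on boundaries of domains with continuous $F$. Catlin and D'Angelo [CD] solved it on the sphere with polynomial $F$ when $\varphi$ is a polynomial.

**Theorem 1.3.** *Let $n,k\geq 1$ and $N\ge A_nk^{n+1}+2n+3$.*

1. *Every $X$ as in Theorem 1.2 has a CR embedding of class $C^k$ into the unit sphere of $\mathbb C^N$.*
2. *Let $\Omega$ be a relatively compact domain with smooth strongly pseudoconvex boundary in a Stein manifold of dimension $n+1$. There is a proper holomorphic embedding $\Omega\to\mathbb B^N$ which extends to a $C^k$ embedding of $\overline\Omega$.*

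**Corollary 1.1.** *For the same $n,k,N$, there is a proper holomorphic embedding $\mathbb B^{n+1}\to\mathbb B^N$ which is $C^k$ on the closed ball, is not rational, and is not $C^{N-n}$ near any boundary point.*

So the least smoothness which forces rationality lies between $c_nN^{1/(n+1)}$ and $N-n$ for large $N$. It also follows that the initial regularity in the smooth reflection principle of Berhanu and Xiao [BX] must grow with the codimension.

The method comes from the Szegő kernel. Tian's theorem [T], in Zelditch's proof [Z], says that the kernel at one high frequency gives a map of almost constant length. Song [S] treated orbifolds by patching local kernels and summing over the local group. The squared length then splits into diagonal terms, which are computed as in the smooth case, and cross terms, which are negligible when the identified points are many wavelengths apart.

A similar splitting appears in our construction. We take a kernel map into a Hilbert space, cut it into cells, and let distant cells share the same coordinates of $\mathbb C^N$. This keeps $N$ independent of the frequency.

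We then add such maps at increasing frequencies, as in Nash [N] and Källén [Ka]. Adding peak functions in directions orthogonal to the current map is the method of [F1, Lo, Ha, Do]. Two further steps give derivatives. The squared length is prescribed to high order by extrapolation in the scale, and the directions are taken orthogonal to an entire osculating space.

We do not determine the optimal order of $N$ in Theorem 1.2. We expect it to be $k^n$.

## 2. CR manifolds and horizontal derivatives

Throughout, $X$ is a smooth compact connected strongly pseudoconvex CR manifold of dimension $2n+1\ge3$, with contact distribution $H$.

**Definition.** $X$ is *embeddable* if it has a smooth CR embedding into some $\mathbb C^m$.

This holds for boundaries in Stein manifolds, and always when $n\ge2$ [Bo]. We assume it from now on, and we fix $\varphi$.

Fix a contact form $\theta$, its Levi metric on $H$, and its volume form $\mu$. They are normalized in Section 4. Let $d$ be the Carnot–Carathéodory distance, and put
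$$Q=2n+2,\qquad l=4n+1.$$
A generic family of $l$ sections spans $H$. If $S:\mathbb R^l\to H$ is the resulting bundle map, replace it by $(SS^*)^{-1/2}S$. This gives real vector fields $Y_1,\dots,Y_l$ such that
$$v=\sum_i\langle v,Y_i\rangle Y_i\qquad(v\in H).\tag{2.1}$$
For a word $I=(i_1,\dots,i_j)$ write $Y_I=Y_{i_1}\cdots Y_{i_j}$ and $|I|=j$.

We use an integer $D\ge2Q$ and a number $\Lambda=2^K$, where $K\geq1$ is an integer. Both are chosen in Section 7. **The letter $C$ denotes constants depending only on $n$.** The phrase "for small $r$" and the symbol $o(1)$ refer to $r\to0$ with $X,\varphi,D,\Lambda$ fixed. They are uniform in all other data.

**Definition.** For a smooth function $f$ with values in a Hilbert space, and for $r>0$, set
$$|f|_r(x)=\sum_{j=0}^D\frac{r^j}{j!}\max_{|I|=j}|Y_If(x)|,\qquad [f]_r(x)=\frac{r^D}{D!}\max_{|I|=D}|Y_If(x)|.$$

The first quantity increases with $r$. The Leibniz rule and the definition give
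$$|\langle f,g\rangle|_r\le|f|_r|g|_r,\qquad [f]_{r/\Lambda}=\Lambda^{-D}[f]_r.\tag{2.2}$$

For $\alpha\in L^1([0,1],\mathbb R^l)$ put $\|\alpha\|=\int_0^1\sum_i|\alpha_i|$. Given $p\in X$ and $s\ge0$, let $\gamma_s$ solve
$$\dot\gamma_s=s\sum_i\alpha_iY_i(\gamma_s),\qquad \gamma_s(0)=p.$$

**Lemma 2.1.**

1. *There is a polynomial $P$ of degree less than $D$, with $P(0)=f(p)$, such that*
$$|f(\gamma_s(1))-P(s)|\le (s\|\alpha\|/r)^D\sup_{\gamma_s}[f]_r.$$
2. *If $Y_If(p)=0$ for all $|I|<D$, then*
$$|f|_r(x)\le\big(1+\sqrt l\,d(x,p)/r\big)^D\sup_{d(y,p)\le d(x,p)}[f]_r(y).$$

**Proof.** Iterate $D$ times the identity
$$f(\gamma_s(\tau))=f(p)+s\int_0^\tau\sum_i\alpha_i\,(Y_if)(\gamma_s).$$
The term of order $j<D$ is $s^j$ times a combination of the $Y_If(p)$, $|I|=j$, with coefficients depending only on $\alpha$. The remainder is an integral over a $D$-simplex. It is at most $(s\|\alpha\|)^D/D!$ times the supremum on $\gamma_s$ of $\max_{|I|=D}|Y_If|$. This proves (1).

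For (2), take a shortest horizontal path from $p$ to $x$. By (2.1) it has the form $\gamma_1$ with $\|\alpha\|\le\sqrt l\,d(x,p)$. Expand $Y_Jf$ to order $D-j$, where $j=|J|$. The polynomial part vanishes, so
$$\frac{r^j}{j!}|Y_Jf(x)|\le\binom Dj(\|\alpha\|/r)^{D-j}\sup_{\gamma_1}[f]_r.$$
Now sum over $j$. ∎

## 3. The $\overline\partial_b$-equation

Let $\Pi$ be the Szegő projector, that is, the orthogonal projection of $L^2(X,\mu)$ onto the CR functions. Since $X$ is embeddable, $\overline\partial_b$ has closed range [HL, K2]. We need one standard consequence; see [FK] for $n\ge2$, and [BS, K1] for the general case.

**Theorem 3.1.** *The projector $\Pi$ preserves $C^\infty(X)$. For each $m$ there are $m'$ and $B$, depending on $X$ and $m$, such that*
$$\|u-\Pi u\|_{C^m}\le B\,\|\overline\partial_bu\|_{C^{m'}}\qquad(u\in C^\infty(X)).$$

## 4. The local model

Let $\mathbb H=\mathbb C^n\times\mathbb R$ be the Heisenberg group. For $\xi=(z,t)$ put
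$$w=|z|^2+it,\qquad|\xi|=|w|^{1/2}.$$
The CR structure is spanned by $\overline Z_j=\partial_{\bar z_j}+iz_j\partial_t$, and $z,w$ are CR functions. The model phase is
$$\psi_0(\xi,\xi')=w+\overline{w'}-2z\cdot\overline{z'}.$$
The Carnot–Carathéodory distance $d_{\mathbb H}$ is comparable to $|\psi_0|^{1/2}$.

We recall the usual normal coordinates; compare [FS]. Near $p\in X$, a linear projection realizes $X$ as a strongly pseudoconvex hypersurface in $\mathbb C^{n+1}$. A quadratic change of coordinates gives CR functions $z_p:X\to\mathbb C^n$ and $w_p:X\to\mathbb C$, vanishing at $p$, such that $(z_p,t_p)$ is a chart near $p$, where $t_p=\operatorname{Im}w_p$. With the appropriate sign of $\theta$, we can arrange
$$dt_p=\theta\ \text{ at }p,\qquad \operatorname{Re}w_p=|z_p|^2+t_p^2+O(|z_p|^3+|t_p|^3).\tag{4.1}$$
We normalize the Levi metric to be $|dz_p|^2$ on $H_p$, and $\mu$ to agree with Lebesgue measure at $p$.

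These choices can be made smoothly in $p$ on each set of a finite cover. For each $p$ choose one of the resulting charts and denote its inverse by $\kappa_p$. Put $\kappa_{p,r}(z,t)=\kappa_p(rz,r^2t)$.

Patch the functions $w_a(x)$ by a partition of unity in the variable $a$. We obtain a smooth function $\psi(x,a)$ on $X\times X$, which is CR in $x$. It satisfies $\psi(a,a)=0$ and $d_x\psi(a,a)=i\theta$, and $\operatorname{Re}\psi\ge0$ near the diagonal. The quadratic part of $\operatorname{Re}\psi(\cdot,a)$ on $H_a$ is the Levi metric.

**Lemma 4.1.** *As $r\to0$, the following limits hold on compact sets, uniformly in $p$.*

1. *$\kappa_{p,r}^*(rY_i)\to Y_i^p$ in $C^\infty$, where the $Y_i^p$ are left invariant horizontal fields satisfying (2.1) on $\mathbb H$. The density of $r^{-Q}\kappa_{p,r}^*\mu$ tends to $1$.*
2. *$r^{-2}\psi(\kappa_{p,r}\xi,\kappa_{p,r}\xi')\to\psi_0(\xi,\xi')$ in $C^\infty$.*
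3. *$r^{-1}d(\kappa_{p,r}\xi,\kappa_{p,r}\xi')\to d_{\mathbb H}(\xi,\xi')$ uniformly.*

**Proof.** By (4.1), the CR structure in the chart is spanned by fields
$$\partial_{\bar z_j}+\big(iz_j+O(|z|^2+|t|)\big)\partial_t.$$
Rescaling gives (1). Statement (3) is the tangent cone theorem for a contact sub-Riemannian manifold [Be].

For (2), give $z,z'$ weight one and $t,t'$ weight two. The Taylor series of $\psi(\kappa_p\xi,\kappa_p\xi')$ has no terms of weight zero or one. So the limit is its part $P$ of weight two.

By (1), $P$ is CR in $\xi$, and both $P$ and $Z_jP$ vanish on the diagonal. The normalization of the differential and of the quadratic part gives $P(\xi,0)=w$. Hence $P=w+b(\xi')\cdot z+c(\xi')$. Since $Z_jw=2\bar z_j$, the conditions on the diagonal give $b=-2\overline{z'}$ and $c=\overline{w'}$. ∎

**Corollary 4.1.** *There is $\epsilon>0$, depending on $X$ and $\varphi$, such that for $d=d(x,a)\le10\epsilon$ and $0<R\le10\epsilon$,*
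$$\operatorname{Re}\psi\ge0,\qquad C^{-1}d^2\le|\psi|\le Cd^2,\qquad|Y_i\psi|\le Cd,\qquad|Y_iY_j\psi|\le C,\tag{4.2}$$
$$C^{-1}d\le|\kappa_a^{-1}(x)|\le Cd,\qquad C^{-1}R^Q\le\mu(B(a,R))\le CR^Q,\qquad\varphi(x)\le2\varphi(a).\tag{4.3}$$
*Here the vector fields act on $x$.*

**Proof.** Apply Lemma 4.1 at $p=a$, with $r=|\kappa_a^{-1}(x)|$ or $r=R$. The limiting quantities have bounds depending only on $n$. The last inequality follows from the continuity and positivity of $\varphi$. ∎

## 5. The kernel map on $X$

Choose a smooth function $0\le\chi\le1$ on $X\times X$, equal to $1$ near the diagonal and supported in $\{d<\epsilon\}$. Put
$$Z=\int_{\mathbb H}|1+w|^{-2D}d\xi.$$
Since $(1+|\xi|^2)/2\le|1+w|\le1+|\xi|^2$, we have
$$Z^{-1}\le C^D,\qquad Z^{-1}\int_{\mathbb H}|\xi|^D|1+w|^{-2D}d\xi\le C^D.\tag{5.1}$$

For $1\le\nu\le D$ let $s_\nu=1+\nu/(20D)$, and define
$$u_{\nu,a}(x)=Z^{-1/2}(s_\nu r)^{-Q/2}\,\chi(x,a)\left(1+\frac{\psi(x,a)}{(s_\nu r)^2}\right)^{-D}.$$
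These are integrals of the type occurring in the parametrix of [BS], with an amplitude concentrated at high frequency:
$$(1+\psi/r^2)^{-D}=\frac1{(D-1)!}\int_0^\infty e^{-\tau\psi/r^2}\,\tau^{D-1}e^{-\tau}d\tau.$$

**Lemma 5.1.** *For small $r$,*
$$|u_{\nu,a}|_r(x)\le C^Dr^{-Q/2}\big(1+d(x,a)/r\big)^{-2D}.$$

**Proof.** Let $h=1+\psi/(s_\nu r)^2$. On the support of $\chi$, (4.2) gives $|h|\ge C^{-1}(1+d/r)^2$. We also have
$$r^{|I|}|Y_Ih|\le C|h|\qquad(1\le|I|\le D).$$
For $|I|\le2$ this follows from (4.2), and for $|I|\ge3$ the left side is $o(1)$.

By the chain rule, $Y_I(h^{-D})$ is a sum over the set partitions of the positions in $I$. Comparing term by term gives
$$r^j|Y_I(h^{-D})|\le|h|^{-D}m^{(j)}(0),\qquad j=|I|,\quad m(s)=\big(1-C(e^s-1)\big)^{-D}.$$
We have $|m|\le2^D$ on a disc whose radius depends only on $n$. Cauchy's inequality gives $m^{(j)}(0)/j!\le2^DC^j$. Finally $|\chi|_r\le2$ for small $r$, and (2.2) applies. ∎

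Let $c_\nu=\prod_{\nu'\ne\nu}s_{\nu'}/(s_{\nu'}-s_\nu)$. Lagrange interpolation gives
$$\sum_\nu c_\nu P(s_\nu)=P(0)\quad(\deg P<D),\qquad\sum_\nu|c_\nu|\le\frac{(42D)^{D-1}}{(D-1)!}\le120^D.\tag{5.2}$$

Let $\eta$ be a smooth real function and $\sigma$ a number such that
$$|\eta|\le240^{-D},\qquad[\eta]_r\le\sigma\le1.\tag{5.3}$$
The weights $f_\nu=(D^{-1}+c_\nu\eta)\varphi$ then satisfy $0\le f_\nu\le2\varphi/D$.

**Definition.** Let $\mathcal H=L^2(\{1,\dots,D\}\times X)$. The *kernel map* $\Phi:X\to\mathcal H$ is
$$\Phi(x)(\nu,a)=\sqrt{f_\nu(a)}\;u_{\nu,a}(x).$$

**Proposition 5.1.** *Uniformly for $\eta$ and $\sigma$ satisfying (5.3),*
$$\big|\,|\Phi|^2-(1+\eta)\varphi\,\big|\le\big(C^D\sigma+o(1)\big)\varphi.$$

**Proof.** Fix $R\geq 1$. In the $\nu$-th term of
$$|\Phi(x)|^2=\sum_\nu\int_X f_\nu(a)|u_{\nu,a}(x)|^2d\mu(a),$$
substitute $a=\kappa_{x,s_\nu r}(\xi)$ on the region $|\xi|\le R$. By Lemma 5.1 and (4.3), the complement contributes at most $C^D\varphi(x)/R$. Lemma 4.1 then gives
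$$\frac{|\Phi(x)|^2}{\varphi(x)}=\frac1Z\int_{|\xi|\le R}\frac{1+\sum_\nu c_\nu\,\eta(\kappa_{x,s_\nu r}\xi)}{|1+w|^{2D}}\,d\xi+O(C^D/R)+o(1).\tag{5.4}$$

For $|\xi|\le R$, choose $\alpha$ with $\|\alpha\|\le C|\xi|$ such that the solution of $\dot\gamma=\sum\alpha_iY_i^x(\gamma)$ in $\mathbb H$ runs from $0$ to $\xi$. Let $\gamma_s$ be the corresponding paths of Lemma 2.1, starting at $x$. By Lemma 4.1(1) and Gronwall's inequality, $\kappa_{x,s}^{-1}(\gamma_s(1))\to\xi$ uniformly as $s\to0$. Lemma 4.1(3) now gives
$$d\big(\gamma_{s_\nu r}(1),\,\kappa_{x,s_\nu r}\xi\big)=o(r).$$

Apply the Landau–Kolmogorov inequality on the integral curves of $Y_i$. By (5.3), it bounds $r|Y_i\eta|$ by a constant depending only on $D$. Hence the values of $\eta$ at the two points above differ by $o(1)$. Lemma 2.1(1) and (5.2) therefore give
$$\Big|\sum_\nu c_\nu\,\eta(\kappa_{x,s_\nu r}\xi)-\eta(x)\Big|\le C^D|\xi|^D\sigma+o(1).$$
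Insert this in (5.4) and use (5.1). Let $r\to0$, and then let $R\to\infty$. ∎

## 6. From Hilbert space to $\mathbb C^N$

We now replace $\Phi$ by a map into a space whose dimension does not depend on $r$.

Choose $\tau\in(0,1)$, depending only on $n$, so that
$$B(p,\tau r)\subset\kappa_{p,r}\{|\xi'|\le1/20\}$$
for small $r$. Let $\mathcal P$ be a maximal $\tau r$-separated subset of $X$. Partition $X$ into Borel sets $X_p\subset B(p,\tau r)$, $p\in\mathcal P$.

By (4.3), a ball of radius $Rr$ contains at most $CR^Q$ points of $\mathcal P$ when $1\le R\le4\epsilon/r$. Since $D\ge2Q$, it follows that
$$\sum_{d(x,p)\le2\epsilon}\big(1+d(x,p)/r\big)^{-D}\le C.\tag{6.1}$$

The partition gives orthogonal decompositions $\mathcal H=\bigoplus\mathcal H_p$ and $\Phi=\sum\Phi_p$. For small $r$, the map $\Phi_p$ vanishes where $d(x,p)>2\epsilon$. By Lemma 5.1 and (4.3),
$$|\Phi_p|_r(x)\le C^D\sqrt{\varphi(x)}\,\big(1+d(x,p)/r\big)^{-2D}.\tag{6.2}$$

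**Lemma 6.1.** *For small $r$ there are subspaces $V_p\subset\mathcal H_p$ of dimension at most $(KD)^{n+1}$ such that*
$$\operatorname{dist}(\Phi_p(x),V_p)\le C^D\Lambda^{-D}\sqrt{\varphi(x)}\qquad\text{when }d(x,p)\le\Lambda r.$$

**Proof.** Write $a=\kappa_{p,r}(\xi')$ for $a\in X_p$. Let $V_p$ consist of the functions
$$(\nu,a)\longmapsto\sqrt{f_\nu(a)}\;s_\nu^{2D-Q/2}\,P\big(\overline{z'},\,\overline{w'}+s_\nu^2\big),$$
where $P$ is a polynomial in $n+1$ variables of degree less than $KD$.

Write $x=\kappa_{p,r}(\xi)$, so that $|\xi|\le C\Lambda$. For small $r$ we have $\chi(x,a)=1$, and Lemma 4.1(2) gives
$$u_{\nu,a}(x)=Z^{-1/2}r^{-Q/2}s_\nu^{2D-Q/2}\Big((1+w)^{-D}(1+y)^{-D}+o(1)\Big),$$
where
$$y=\frac{s_\nu^2-1+\overline{w'}-2z\cdot\overline{z'}}{1+w}.$$
Since $|1+w|\ge\max(1,2|z|)$ and $|\xi'|\le1/20$, we have $|y|<1/4$.

The coefficient of $y^j$ in $(1+y)^{-D}$ has modulus at most $2^{D+j}$. So the terms with $j\ge KD$ sum to at most $2^{D+1}\Lambda^{-D}$ in modulus. The other terms give an element of $V_p$. The estimate follows from (5.1) and $\mu(X_p)\le Cr^Q$. ∎

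**Proposition 6.1.** *There are an integer $N\le C\Lambda^Q(KD)^{n+1}$ and a number $r_0>0$ with the following property. Let $r\le r_0$, and let $\eta$ satisfy (5.3) with $\sigma\ge\Lambda^{-D}$. Let $F:X\to\mathbb C^N$ be a smooth CR map with $[F]_r\le\beta\sqrt\varphi$. Then there is a smooth CR map $g:X\to\mathbb C^N$ such that*

1. $|g|_r\le C^D\sqrt\varphi$;
2. $\big|\,|g|^2-(1+\eta)\varphi\,\big|\le C^D\sigma\varphi$;
3. $|\langle F,g\rangle|_r\le C^D\beta\varphi+r^D\sqrt\varphi\,|F|_r$.

*The number $r_0$ depends only on $X,\varphi,D,\Lambda$.*

**Proof.** **Choice of directions.** Let $J_p\subset\mathbb C^N$ be the complex span of the vectors $Y_IF(p)$, $|I|<D$. The Taylor series of a smooth CR function at $p$ is a formal power series in $(z_p,w_p)$. Thus $J_p$ lies in the span of the coefficients of degree less than $D$, and $\dim J_p\le D^{n+1}$.

Choose linear isometries $T_p:V_p\to\mathbb C^N$ one at a time. We require the range of $T_p$ to be orthogonal to $J_p$, and to the range of every earlier $T_{p'}$ with $d(p,p')\le2\Lambda r$. There are at most $C\Lambda^Q$ such points $p'$. So the choice is possible with a fixed $N$ of the stated size.

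Let $\pi_p$ be the orthogonal projection onto $V_p$, and put
$$G_p=T_p\pi_p\Phi_p,\qquad G=\sum_pG_p.$$
Each $G_p$ satisfies (6.2). By (6.1), $|G|_r\le C^D\sqrt\varphi$.

**The squared length.** Fix $x$. Call $p$ *near* if $d(x,p)\le\Lambda r$, and *far* otherwise. By (6.1) and (6.2),
$$\sum_{\rm far}|G_p(x)|\le\sum_{\rm far}|\Phi_p(x)|\le C^D\Lambda^{-D}\sqrt{\varphi(x)}.$$
The vectors $G_p(x)$ for near $p$ are mutually orthogonal. Hence
$$\Big|\sum_{\rm near}G_p(x)\Big|^2=\sum_{\rm near}|\Phi_p(x)|^2-\sum_{\rm near}\operatorname{dist}(\Phi_p(x),V_p)^2.$$
By Lemma 6.1, the last sum is at most $C^D\Lambda^{Q-2D}\varphi(x)$. Together these estimates give
$$\big|\,|G|^2-|\Phi|^2\big|\le C^D\Lambda^{-D}\varphi.$$
Take $r$ so small that the $o(1)$ in Proposition 5.1 is at most $\Lambda^{-D}$. Then $G$ satisfies (2).

**The product with $F$.** Let $E_p$ be the orthogonal projection of $\mathbb C^N$ onto the range of $T_p$. Then $Y_I(E_pF)(p)=0$ for $|I|<D$. For $d(x,p)\le2\epsilon$, Lemma 2.1(2) and (4.3) give
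$$|E_pF|_r(x)\le C^D\beta\sqrt{\varphi(x)}\,\big(1+d(x,p)/r\big)^D.$$
We have $\langle F,G_p\rangle=\langle E_pF,G_p\rangle$ for every $p$, near or far. So (2.2), (6.2) and (6.1) give
$$|\langle F,G\rangle|_r\le C^D\beta\varphi.$$

**The Szegő correction.** Since $\psi$ is CR in $x$,
$$\overline\partial_bu_{\nu,a}=Z^{-1/2}(s_\nu r)^{2D-Q/2}\big((s_\nu r)^2+\psi\big)^{-D}\,\overline\partial_b\chi.$$
On the support of $\overline\partial_b\chi$, we have $\operatorname{Re}\psi\ge0$, and $|\psi|$ is bounded below. Thus $\overline\partial_bG_p=O(r^{2D})$ in every $C^m$ norm. Here the constant depends on $X,\varphi,D,m$, but not on $F$ or $\eta$.

There are $O(r^{-Q})$ cells. Put $g=\Pi G$. Theorem 3.1 gives $\|g-G\|_{C^D}=O(r^{2D-Q})$. For small $r$ we therefore have
$$|g-G|_r\le r^D\sqrt\varphi\le\Lambda^{-D}\sqrt\varphi.$$
The three estimates for $g$ now follow from those for $G$. ∎

## 7. Proof of the main theorems

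**Proof of Theorem 1.2.** We may treat each component of $X$ separately. Put
$$q=2k+n,\qquad D=8q,\qquad\lambda=\Lambda^q.$$
Then $D\ge2Q$ and $\Lambda^D=\lambda^8$. The number $\Lambda\ge240^8$ will be fixed below, depending only on $n$.

Take $N$ and $r_0$ from Proposition 6.1. Decrease $r_0$ so that $r_0\le\Lambda^{-1}$ and $|1/\varphi|_{r_0}\le2/\varphi$. Put $r_j=r_0\Lambda^{-j}$.

We construct smooth CR maps $g_j$, each satisfying Proposition 6.1(1) at scale $r_j$. Set $F_j=\sum_{i<j}\lambda^{-i}g_i$, and define $\eta_j$ by
$$\varphi-|F_j|^2=\lambda^{-2j}(1+\eta_j)\varphi.\tag{7.1}$$
The inductive hypothesis is
$$|\eta_j|\le\lambda^{-2},\qquad[\eta_j]_{r_j}\le\lambda^{-5},\qquad[F_j]_{r_j}\le\lambda^{-5-j}\sqrt\varphi.\tag{7.2}$$
It holds for $j=0$, since $F_0=0$ and $\eta_0=0$.

Assume (7.2) for $j$, and let $\eta=\eta_j-\lambda^{-2}$. Then $|\eta|\le\lambda^{-1}\le240^{-D}$. Let $g_j$ be given by Proposition 6.1 with
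$$r=r_j,\qquad F=F_j,\qquad\sigma=\lambda^{-5},\qquad\beta=\lambda^{-5-j}.$$
We have
$$|F_j|_{r_j}\le\sum_{i<j}\lambda^{-i}|g_i|_{r_i}\le2C^D\sqrt\varphi,\qquad\lambda^jr_j^D=r_0^D\lambda^{-7j}\le\lambda^{-8}.$$
So Proposition 6.1(3) gives $\lambda^j|\langle F_j,g_j\rangle|_{r_j}\le C^D\lambda^{-5}\varphi$. Put
$$h=\frac{|g_j|^2+2\lambda^j\operatorname{Re}\langle F_j,g_j\rangle}{\varphi}.$$
By Proposition 6.1 and (2.2), there is a constant $C_1\ge1$, depending only on $n$, such that
$$|h-1-\eta|\le C_1^D\lambda^{-5},\qquad|h|_{r_j}\le C_1^D,\qquad|g_j|_{r_j}\le C_1^D\sqrt\varphi.$$

Since $C_1$ does not depend on $\Lambda$, we can fix $\Lambda$ to be a power of two with $\Lambda\ge\max(240,2C_1)^8$. Then $1+C_1^D\le\lambda$.

Expanding $|F_j+\lambda^{-j}g_j|^2$ in (7.1) gives
$$\eta_{j+1}=\lambda^2(1+\eta-h).$$
Passing from $r_j$ to $r_{j+1}$ multiplies $[\,\cdot\,]_r$ by $\lambda^{-8}$. Therefore
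$$|\eta_{j+1}|\le\lambda^2C_1^D\lambda^{-5}\le\lambda^{-2},$$
$$[\eta_{j+1}]_{r_{j+1}}\le\lambda^{-8}\lambda^2(1+C_1^D)\le\lambda^{-5},$$
$$[F_{j+1}]_{r_{j+1}}\le\lambda^{-8}\lambda^{-j}(1+C_1^D)\sqrt\varphi\le\lambda^{-5-(j+1)}\sqrt\varphi.$$
This completes the induction.

The fields $Y_i$ and $[Y_i,Y_{i'}]$ span $TX$. So the $C^k$ norm is controlled by horizontal derivatives of order at most $2k\le D$. Hence, with $B$ independent of $j$,
$$\|\lambda^{-j}g_j\|_{C^k}\le B\,\Lambda^{-qj}\Lambda^{2kj}=B\Lambda^{-nj}.\tag{7.3}$$
Thus $F_j$ converges in $C^k$ to a CR map $F$, and (7.1) gives $|F|^2=\varphi$. Since $\Lambda$ depends only on $n$ and $D\le8(n+2)k$, we have $N\le A_nk^{n+1}$.

For the lower bound we count jets, as in [F1]. Suppose that on $S^{2n+1}$ every smooth positive function equals $|F|^2$ for some $C^k$ CR map $F$ into $\mathbb C^N$. Such an $F$ extends holomorphically to the ball and is $C^k$ on the closure. Its $k$-jet at a fixed boundary point is therefore a holomorphic polynomial.

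The map from this jet to the $k$-jet of $|F|^2$ on the sphere is a real polynomial map, and its image contains an open set. Comparing dimensions gives
$$2N\binom{k+n+1}{n+1}\ge\binom{k+2n+1}{2n+1}.$$
Hence $2N\ge\big(k/(2n+1)\big)^n$. ∎

**Proof of Theorem 1.3.** By generic linear projection, $X$ has a smooth CR embedding $\iota$ into $\mathbb C^{2n+3}$. Rescale it so that $|\iota|<1$. Apply Theorem 1.2 to $\varphi=1-|\iota|^2$. Then $(\iota,F)$ is a $C^k$ CR embedding into the unit sphere. Adding zero components gives every larger target dimension. This proves (1).

For (2), let $\iota$ be a holomorphic embedding of the Stein manifold into $\mathbb C^{2n+3}$, rescaled so that $|\iota|<1$ on $\overline\Omega$. Construct $F$ as above on $X=\partial\Omega$. Each $g_j$ extends holomorphically to $\Omega$, smoothly up to the boundary [KR].

Choose finitely many global holomorphic vector fields spanning the holomorphic tangent bundle over $\overline\Omega$. The derivatives of $g_j$ along these fields are holomorphic. By the Cauchy–Riemann equations, their boundary values are controlled by tangential derivatives of at most the same order. The maximum principle gives
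$$\|g_j\|_{C^k(\overline\Omega)}\le B'\|g_j\|_{C^k(X)},$$
with $B'$ independent of $j$. By (7.3), $F$ extends to a $C^k$ map on $\overline\Omega$ which is holomorphic in $\Omega$.

The function $|\iota|^2+|F|^2$ is strictly plurisubharmonic in $\Omega$ and equals $1$ on the boundary. It is therefore less than $1$ in $\Omega$. So $(\iota,F)$ is a proper embedding of $\Omega$ into the ball, and a $C^k$ embedding of $\overline\Omega$. ∎

## 8. Examples

**Example 1.** Let $X$ be the unit sphere of $\mathbb C^{n+1}$, and take
$$\varphi=\frac{15-|e^{z_1}|^2}{16}>0.$$
Let $F$ be given by Theorem 1.2 and extended to the ball. As in the proof of Theorem 1.3,
$$z\longmapsto\Big(\frac z4,\ \frac{e^{z_1}}4,\ F(z)\Big)$$
is a proper holomorphic embedding between balls, of class $C^k$ on the closure. One of its components is transcendental. By Theorem 1.1 it is not $C^{N-n}$ near any boundary point. This proves Corollary 1.1.

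**Example 2.** Let $(L,h)\to M$ be a positive Hermitian line bundle over a compact complex manifold of dimension $n\ge1$, and let $X\subset L^*$ be the unit circle bundle. Then $X$ is embeddable. The Fourier coefficients of a CR map $X\to\mathbb C^N$ are $N$-tuples $S_m$ of holomorphic sections of $L^m$.

Apply Parseval's formula on each fiber to the embedding of Theorem 1.3. It gives the exact identity
$$\sum_{m\ge0}\|S_m(z)\|_{h^m}^2=1\qquad(z\in M),$$
with at most $N$ sections in each degree, where $N$ depends only on $n$ and $k$.

An embedding into a sphere with a single weight $m$ would make $Ric(h)$ exactly a rescaled pullback of the Fubini–Study form. This is impossible unless $h$ is real analytic. When all weights are allowed, an exact embedding exists for every smooth $h$.
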